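\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\varsigma}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Line tension of shocks in driven lattice gases]{Line tension of shocks and the Euler equation for driven lattice gases with arbitrary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
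\subjclass[2020]{Primary: 60K35, 82C22; Secondary: 35L65, 35F21, 60F10}
\keywords{Hydrodynamic limit, Euler scaling, non-attractive particle systems, replacement lemma, nonconvex flux, shocks}

\begin{abstract}
We prove local equilibrium in the Euler scaling, for all times and from arbitrary initial states, for one-dimensional lattice gases with one conserved quantity, finite-range rates and a finite-range Gibbs invariant measure. The only condition on the flux is that it does not vanish identically. The dynamics need not be attractive, and no viscosity is added. The replacement lemma holds with superexponential accuracy, and the density is exponentially tight in $L^1$. Every limit point is a weak solution of the conservation law, and its shocks above any given size have finite total length. These results follow from a Peierls bound for the height function. We obtain that bound from a one-block estimate at the random point where a test function touches the height function, together with a Liouville theorem.
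\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Driven lattice gases and the Euler equation}

A driven lattice gas is a system of particles that hop with a preferred direction. When space and time are rescaled by the same large factor, its density is expected to solve a scalar conservation law. To derive this law one has to replace the microscopic current by a function of the macroscopic density. After shocks have formed, the available proofs of this replacement require either that the dynamics preserve the order of configurations or that its symmetric part be sped up with the size of the system. We prove it in one dimension without either requirement.

Fix integers $K,R\geq1$, and let $S=\{0,\dots,K\}$, $\T_N=\Z/N\Z$ and $\Omega_N=S^{\T_N}$. A \emph{move at $x$} replaces the word $w=(\eta(x),\dots,\eta(x+R))$ by a different word $w'$ with the same sum. It occurs at a rate $c(w,w')\geq0$ that does not depend on $x$ or $N$. Writing $\eta^{x,w'}$ for the new configuration, the generator is
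\[
 \LL F(\eta)=\sum_{x\in\T_N}\sum_{w'}c(\eta|_{[x,x+R]},w')\big[F(\eta^{x,w'})-F(\eta)\big].
\]
Every translation-invariant conservative dynamics of finite range has this form.

The \emph{height function} $h(t,x)$, $x\in\Z$, satisfies $h(t,x)-h(t,x-1)=\eta_t(x)$ and $h(0,0)=0$. At each move, $h(t,x)$ decreases by the net number of particles that cross from the left of $x+\frac12$ to its right. We interpolate linearly in $x$, so that $0\leq\partial_xh\leq K$. The instantaneous current is the local function $W$ defined by
\[
 \LL h(x)=-\tau_xW,\qquad\text{so that}\qquad \LL\eta(x)=\tau_{x-1}W-\tau_xW,
\]
where $\tau_x$ is the shift. For a local function $\psi$ and $\ell\in\N$ we use the block averages
\[
 \psi^\ell(x)=\frac1\ell\sum_{y=x+1}^{x+\ell}\tau_y\psi,\qquad
 \eta^\ell(x)=\frac1\ell\sum_{y=x+1}^{x+\ell}\eta(y).
\]
For real $x$, $\psi^\ell(t,x)$ denotes $\psi^\ell(\lceil x\rceil)$ evaluated at $\eta_t$, and likewise for $\eta^\ell(t,x)$.

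\subsection{Assumptions and the main results}

We make three assumptions.
\begin{itemize}
\item[(H1)] There is a function $\mathcal U$ of $\eta(0),\dots,\eta(R)$ such that the probability measure $\pi_N\propto\exp(-\sum_x\tau_x\mathcal U)$ is invariant for all large $N$.
\item[(H2)] There is $R'$ with the following property. If two configurations on $\Z$ agree outside a finite interval and have the same sum on it, then they are joined by a finite chain of moves of positive rate, or reversals of such moves, whose words lie within distance $R'$ of that interval.
\end{itemize}
Condition (H2) holds, for example, if every admissible jump of one particle to the next site on the right has positive rate. For $\rho\in[0,K]$ let $\nu_\rho$ be the Gibbs state of $\mathcal U$ with density $\rho$, and set $\widehat\psi(\rho)=\nu_\rho(\psi)$. The \emph{flux} is $j=\widehat W$.
\begin{itemize}
\item[(H3)] The flux $j$ is not identically zero.
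\end{itemize}
The expected macroscopic equation on $\T=\R/\Z$ is
\begin{equation}\label{euler}
 \partial_tu+\partial_xj(u)=0 .
\end{equation}
We write $\PP_\mu$ for the law of the process started from $\mu$, and $\PP$ for the stationary process with marginal $\pi_N$, defined for all $t\in\R$. Conditions (H1)--(H3) are in force throughout.

\begin{theorem}[Replacement lemma]\label{thm:repl}
Let $\psi$ be a local function, $T\in\N$, $\delta>0$ and $A\geq1$. There are $\ell_*$, $a>0$ and $N_0$ such that, for $N\geq N_0$ and every initial law $\mu$,
\[
 \PP_\mu\Big(\max_{\ell_*\leq\ell,\ell'\leq aN}\ \frac1{TN^2}\int_0^{TN}\!\!\int_0^N
 \big|\psi^\ell(t,x)-\widehat\psi\big(\eta^{\ell'}(t,x)\big)\big|\,dx\,dt>\delta\Big)\leq e^{-AN}.
\]
\end{theorem}

For a square $Q$ put $\osc_Qu=\inf_k|Q|^{-1}\int_Q|u-k|$. Let $\Sigma_\delta(u)$ be the set of $z\in(0,\infty)\times\T$ such that $\liminf\osc_Qu>\delta$ as the squares $Q$ centered at $z$ shrink to $z$. This set contains all jump points of $u$ of size greater than $2\delta$.

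\begin{theorem}[Euler equation]\label{thm:euler}
Let $\mu_N$ be arbitrary initial laws, let $\ell_N\to\infty$ with $\ell_N/N\to0$, and set $u_N(t,x)=\eta^{\ell_N}(Nt,Nx)$.
\begin{itemize}
\item[(i)] For each $T\in\N$, the laws of $u_N$ are exponentially tight at speed $N$ in $L^1((0,T)\times\T)$. If a closed subset $\mathcal F$ of this space contains no weak solution of \eqref{euler}, then $N^{-1}\log\PP_{\mu_N}(u_N\in\mathcal F)\to-\infty$.
\item[(ii)] For each $\delta>0$ there is $C_\delta$ such that, for all $m,T\in\N$, $A\geq1$, $t_0\geq0$, and every tiling of $[t_0,t_0+T]\times\T$ by a grid of squares $Q$ of side $1/m$,
\[
 \limsup_{N\to\infty}\frac1N\log\PP_{\mu_N}\Big(\sum_Q(\osc_Qu_N-\delta)_+>C_\delta Am\Big)\leq-A .
\]
\item[(iii)] Suppose that $N^{-1}\sum_x\eta_0(x)\delta_{x/N}\to u_0\,dx$ weakly, in probability. Then every limit point of the laws of $u_N$ in $L^1_{\rm loc}([0,\infty)\times\T)$ is carried by weak solutions $u$ of \eqref{euler} with initial value $u_0$. Almost surely,
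\[
 \mathcal H^1(\Sigma_\delta(u))\leq C'_\delta\quad\text{for all }\delta>0,\qquad
 \lim_{T\to\infty}\int_T^{T+1}\!\!\int_\T\Big|u-\int_\T u_0\Big|\,dx\,dt=0,
\]
where $C'_\delta$ depends only on $\delta$ and the model.
\end{itemize}
\end{theorem}

Both theorems rest on a bound in the microscopic variables. For $z\in\R^2$ and $r>0$ set
\[
 h_{z,r}(t,x)=r^{-1}\big[h(z+r(t,x))-h(z)\big].
\]
The square $z+[0,r]^2$ is \emph{$\eps$-flat} if there is $k\in[0,K]$ such that
\[
 |h_{z,r}(t,x)-kx+j(k)t|\leq\eps\qquad\text{for all }(t,x)\in[0,1]^2.
\]
When $N/r$ is an integer, a \emph{grid of mesh $r$} is a set $z_0+r\Z^2$ taken modulo $(0,N)$. Its squares are the sets $z+[0,r]^2$ with $z$ in the grid.

\begin{theorem}[Line tension]\label{thm:peierls}
For every $\eps>0$ there are $c>0$ and $r_0$ such that, for any $n$ distinct squares of a grid of mesh $r\geq r_0$,
\[
 \PP(\text{none of them is $\eps$-flat})\leq e^{-crn}.
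\]
The constants do not depend on $N$, $n$ or the grid.
\end{theorem}

\begin{remark}
A standard example is the Katz--Lebowitz--Spohn model \cite{KLS}. Here $K=1$, and the moves
\[
 0100\to0010,\qquad 1100\to1010,\qquad 0101\to0011,\qquad 1101\to1011
\]
have rates $1+\alpha$, $1+\beta$, $1-\beta$, $1-\alpha$, with $|\alpha|,|\beta|<1$. Conditions (H1)--(H3) hold with $\mathcal U=\eta(0)\eta(1)\log\frac{1+\beta}{1-\beta}$. By the criterion of \cite{GS}, this model is attractive only if $\alpha=\beta=0$. For strong repulsion its flux has two maxima \cite{PS,HKPS}.
\end{remark}

\begin{remark}
Condition (H3) cannot be dropped. If $j\equiv0$, the one-block estimate shows that macroscopic profiles do not move on this time scale. A profile whose period is small compared with $a$ then contradicts Theorem~\ref{thm:repl}.

We prove neither an entropy inequality nor uniqueness of the limit point. For a nonconvex flux, even deterministic regularizations of \eqref{euler} can select shocks that violate Kruzhkov's conditions \cite{JMS}, so a selection rule may have to depend on the rates.
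\end{remark}

\begin{remark}
Part (ii) shows that the Jensen--Varadhan functional \cite{Je,Va} cannot be the large deviation rate function of any of these models when $j''$ changes sign. That functional is the positive part of the production of the thermodynamic entropy $s(\rho)$, a function with $s''>0$ on $(0,K)$. Across a shock between $\rho_1<\rho_2$ the production is $\pm\int_{\rho_1}^{\rho_2}s''(j-\text{chord})\,d\rho$. If $j''$ takes both signs, so does this integral, and hence it vanishes for some pair. A travelling square wave between these two values is a weak solution on which the functional is zero for every $T$. By (ii) with $m=1$, however, a small neighborhood of this wave has probability at most $e^{-cTN}$ for large $T$ and $N$, whatever the initial law. For a viscous PDE model, the inadequacy of the functional for nonconvex flux was observed in \cite{BBMN}.
\end{remark}

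\subsection{Relation to the diffusive problem}

In the diffusive scaling, Theorem~\ref{thm:repl} is the replacement lemma of Guo, Papanicolaou and Varadhan \cite{GPV}, in the superexponential form of Kipnis, Olla and Varadhan \cite{KOV}. Its proof uses that the total entropy production is $O(N)$. Spread over $N$ bonds and a time $N^2$, this is small enough to compare blocks at a small macroscopic distance.

In the Euler scaling the available time is only $N$. The one-block estimate survives, but the same comparison reaches only distances $o(\sqrt N)$. The remaining scales cannot be handled by the Dirichlet form alone, since the statement is false when $j\equiv0$. We control them through the nonlinearity of $j$.

\subsection{Ideas and strategies}

The argument has one probabilistic step, which is followed by two deterministic ones.

\medskip
\noindent\textit{One block at the point of contact.}
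Touch the height function from above or below by a smooth function $\phi$. At the point of contact the block density equals $\partial_x\phi$, however much it oscillates elsewhere. The one-block estimate at that single point should therefore give $\partial_t\phi+j(\partial_x\phi)=0$. The point is random, so we replace the maximum by a soft maximum. This tilts the measure on a block of length $\ell$ by at most $e^{C\lambda\ell}$, where $\lambda$ is the softness parameter. We take $\lambda$ small enough for the equivalence of ensembles to absorb the tilt, and then $\ell\gg1/\lambda$ to fix the slope. Violating the equation at the contact point for a time $r$ then costs $e^{-cr}$.

\medskip
\noindent\textit{From contact to flatness.}
The estimate holds for both signs of $\partial_t\phi+j(\partial_x\phi)$. A limiting height function that incurs no cost is thus a viscosity solution both forward and backward in time. On the whole plane such a function is affine. Compactness reduces this Liouville property to finitely many test functions and gives Theorem~\ref{thm:peierls}.

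\medskip
\noindent\textit{Passing through all scales.}
By Theorem~\ref{thm:peierls}, the squares of side $r$ that are not flat occupy a fraction $O(r/N+1/r)$ of space-time. This is summable over dyadic $r$. Flatness at every scale would still allow the density to drift slowly across the $\log N$ scales. To exclude this, we note that the averages of density and current over nested squares form a martingale that stays near the graph of $j$. Such a martingale cannot cross an interval on which $j''\neq0$.

\subsection{Related works}

For attractive systems, Rezakhanlou \cite{Re} proved convergence to the entropy solution by coupling. In one dimension this was extended to attractive systems without explicit invariant measures; see Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS}. Gobron and Saada \cite{GS} characterized the attractive exclusion processes with speed change. Yau's relative entropy method \cite{Yau} needs no monotonicity, but it applies only while the solution is smooth; see \cite[Chapters 6 and 8]{KL} for both approaches.

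The closest results for non-attractive systems after shocks are those of Fritz \cite{Fr}, Fritz and T\'oth \cite{FT}, and Fritz and Nagy \cite{FN}, which adapt Tartar's compensated compactness \cite{Ta}. They multiply the symmetric part of the generator by a factor much larger than $\sqrt N$. In that regime they also obtain entropy inequalities, and \cite{FT} treats two conservation laws. For the totally asymmetric simple exclusion process, Jensen \cite{Je} and Varadhan \cite{Va} showed that deviations from weak solutions are superexponentially unlikely, and Quastel and Tsai \cite{QT} proved the full large deviation principle. To our knowledge, the replacement lemma after shocks has not been published for a general class of non-attractive models with fixed rates.

Several ingredients have precedents. Viscosity solutions \cite{CL} were used for monotone growth models by Rezakhanlou \cite{Re2}. Exponentiating the height function goes back to G\"artner \cite{Ga}. In the study of spin glasses, Mourrat \cite{Mo} exploited concentration at the contact points of a test function. Our Liouville theorem uses the kinetic formulation of \cite{LPT} and the simplest case of the interaction identity of Golse and Perthame \cite{GP}.

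\subsection{Other notations}

Constants $C$ and $c$ are positive and never depend on $N$. Expectation under $\pi_N$ is written $E$, and expectation under $\PP$ is written $\EE$. There is a constant $C_0$ with $\pi_N(\eta)\geq e^{-C_0N}$ for all $\eta$. Hence, for events determined by nonnegative times,
\begin{equation}\label{change}
 \PP_\mu\leq e^{C_0N}\PP\qquad\text{for every }\mu .
\end{equation}

\subsection{Organization of the paper}

Section~\ref{sec:block} proves a one-block estimate with configuration-dependent weights, and Section~\ref{sec:contact} applies it at a contact point. Theorem~\ref{thm:peierls} is proved in Section~\ref{sec:peierls}. Section~\ref{sec:scales} compares microscopic and macroscopic averages, and Section~\ref{sec:euler} completes the proofs of Theorems~\ref{thm:repl} and~\ref{thm:euler}. Three auxiliary lemmas are proved in the appendix.

\section{Equilibrium states and weighted block estimates}\label{sec:block}

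We first recall the equilibrium facts that we use and then prove the weighted one-block estimate.

\subsection{Gibbs states and the Dirichlet form}

For a shift-invariant probability measure $\nu$ on $S^\Z$, let $\mathcal P(\nu)$ be its specific entropy minus $\nu(\mathcal U)$. This functional is upper semicontinuous. By the standard theory of one-dimensional Gibbs states \cite{Ge}, $\nu_\rho$ is the unique maximizer of $\mathcal P$ among measures of density $\rho$. It is an ergodic Markov chain of finite order, given by a transfer matrix.

The leading eigenvalue of this matrix remains simple at fugacity zero, where the density has a simple zero. The same holds for holes at infinite fugacity. Consequently each $\widehat\psi$ is real analytic on the closed interval $[0,K]$. No move is possible in the empty or the full configuration, so $j(0)=j(K)=0$. Thus (H3) says that $j$ is not affine, and $j''$ has finitely many zeros in $[0,K]$. We extend $j$ to a $C^2$ function on $\R$ with bounded derivative.

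By (H1), the Dirichlet form is
\[
 D(F)=-E[F\LL F]=\sum_xD_x(F),\qquad
 D_x(F)=\frac12\sum_{w'}E\big[c(\eta|_{[x,x+R]},w')\big(F(\eta^{x,w'})-F(\eta)\big)^2\big].
\]
For bounded measurable $V$ we have the Feynman--Kac bound
\begin{equation}\label{FK}
 \EE\exp\int_{s_1}^{s_2}V(s,\eta_s)\,ds\leq
 \exp\int_{s_1}^{s_2}\sup_{E[F^2]=1}\big\{E[V(s,\cdot)F^2]-D(F)\big\}\,ds .
\end{equation}
It follows by differentiating $E[v^2]$ along the solution of $\partial_sv+\LL v+Vv=0$ with $v(s_2)=1$, and does not require reversibility; see \cite[Appendix 1]{KL}.

\subsection{A one-block estimate with weights}

Given $\ell$, an \emph{$x$-fiber} is the set of configurations with prescribed values outside $\{x+1,\dots,x+\ell\}$ and a prescribed sum on this block. For a local function $\psi$ put
\[
 X_x=\big|\psi^\ell(x)-\widehat\psi(\eta^\ell(x))\big| .
\]

\begin{proposition}\label{prop:block}
Let $\psi$ be local and $\eps>0$. There are $\kappa>0$ and $\ell_0$ such that, for each $\ell\geq\ell_0$, there are $\theta\in(0,1]$ and $N_0$ with the following property. Let $N\geq N_0$, and let $p_x(s,\eta)\in[0,1]$, $x\in\T_N$, be measurable weights. Assume that $\sum_xp_x(s,\eta)=n(s)$ does not depend on $\eta$, and that
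\begin{equation}\label{ratio}
 \max_\FF p_x(s,\cdot)\leq e^{\kappa\ell/2}\min_\FF p_x(s,\cdot)\qquad\text{for every $x$-fiber }\FF .
\end{equation}
Then
\[
 \EE\exp\Big(\theta\int_{s_1}^{s_2}\sum_x(p_xX_x)(s,\eta_s)\,ds\Big)\leq\exp\Big(2\eps\theta\int_{s_1}^{s_2}n(s)\,ds\Big).
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:ensembles} gives $\kappa$ and $\ell_0$ such that $\pi_N(X_x>\eps\mid\FF)\leq e^{-\kappa\ell}$ on every $x$-fiber. Fix $s$ and a function $F$. On a fiber $\FF$ let $\omega=\max_\FF F-\min_\FF F$. Then $F^2\leq2\min_\FF F^2+2\omega^2$ on $\FF$, and \eqref{ratio} yields
\[
 E[p_x\mathbf 1_{X_x>\eps}F^2\mid\FF]
 \leq2e^{-\kappa\ell}\max_\FF p_x\,\min_\FF F^2+2\omega^2
 \leq2e^{-\kappa\ell/2}E[p_xF^2\mid\FF]+2\omega^2 .
\]
Let $I$ be the block enlarged by $R'$ on each side. By (H2), $\omega^2$ is at most $C_\ell$ times the sum of the squared increments of $F$ along all moves of positive rate inside $I$, between configurations that agree with those of $\FF$ outside $I$. These configurations have comparable $\pi_N$-weights, with a constant depending on $\ell$. Therefore $E[\omega^2]\leq C_\ell\sum_{y\in I}D_y(F)$.

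Since $X_x\leq2\|\psi\|_\infty$, we may increase $\ell_0$ and sum over $x$ to obtain
\[
 E\Big[\sum_xp_xX_xF^2\Big]\leq2\eps\,n(s)E[F^2]+C'_\ell D(F).
\]
Take $\theta=\min\{1,1/C'_\ell\}$ and apply \eqref{FK}.
\end{proof}

\section{Estimates at a contact point}\label{sec:contact}

In this section we bound the probability that the height function violates $\partial_th+j(\partial_xh)=0$ where it is touched by a smooth function. The violation is measured as follows.

\begin{definition}
A \emph{test} consists of a rectangle $B=[t_1,t_2]\times[x_1,x_2]$ with sides of length at most $\frac12$, a function $\phi\in C^2(\R^2)$, a sign $\sg=\pm1$ and a number $\delta>0$, such that
\[
 |\partial_t\phi+j(\partial_x\phi)|\geq\delta\quad\text{on }B .
\]
Let $\sg'$ be the sign of $\partial_t\phi+j(\partial_x\phi)$ on $B$, and put $\bar t=t_2-t_1$. For a function $f$ that is continuous in $x$, let
\[
 \mathfrak m(t)=\max_{x_1\leq x\leq x_2}\sg(f-\phi)(t,x).
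\]
We say that $f$ \emph{fails} the test if both of the following hold:
\begin{gather}
 \inf_{t_1\leq t\leq t_2}\Big[\mathfrak m(t)-\max_{i=1,2}\sg(f-\phi)(t,x_i)\Big]>\delta,\label{F1}\\
 \sg\sg'\big(\mathfrak m(t_2)-\mathfrak m(t_1)\big)>-\delta\bar t/8 .\label{F2}
\end{gather}
\end{definition}

Condition \eqref{F1} keeps the contact point in the interior. For a smooth solution $f$, the function $\sg\sg'\mathfrak m$ would then decrease at rate at least $\delta$, which \eqref{F2} rules out.

Fix a test, a point $z=(s_0,y_0)$, a scale $r\leq N$, and parameters $\lambda,\theta\in(0,1]$ and $\ell\in\N$. We always take $r$ large compared with $\ell$. In this section $C$ depends only on the model and the test. Put
\[
 s_i=s_0+rt_i,\qquad I=\Z\cap[y_0+rx_1,y_0+rx_2]=\{a,\dots,b\},
\]
\[
 \Phi(s,y)=r\phi\Big(\frac{s-s_0}r,\frac{y-y_0}r\Big),\qquad
 H(s,y)=\frac1\ell\sum_{i=1}^\ell h(s,y+i).
\]
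Then $H(y)-H(y-1)=\eta^\ell(y)$ and $\LL H(y)=-W^\ell(y)$. For $s\in[s_1,s_2]$ and $y\in I$ define
\[
 g=\sg(H-\Phi),\qquad
 M(s)=\frac1\lambda\log\sum_{y\in I}e^{\lambda g(s,y)},\qquad
 p_y=e^{\lambda(g(s,y)-M(s))} .
\]
The weights $p_y$ sum to one. They involve only height differences, so they are functions of $(s,\eta_s)$. Finally, let
\[
 Y=\sg\sg'M,\qquad \mathcal G=\theta^{-1}e^{-\theta Y}(\partial_s+\LL)e^{\theta Y}.
\]

\begin{lemma}\label{lem:soft}
For every configuration and every $s\in[s_1,s_2]$,
\begin{gather}
 \mathcal G\leq-\sg'\sum_{y\in I}p_y\big(W^\ell(y)+\partial_s\Phi(s,y)\big)+\frac C\ell,\label{drift}\\
 \sum_{y\in I}p_y\big|\eta^\ell(y)-\partial_y\Phi(s,y)\big|^2\leq\frac C{\lambda\ell}+\frac C\lambda(p_a+p_b).\label{slope}
\end{gather}
\end{lemma}

\begin{proof}
Let $e$ denote a move, $c_e$ its rate, and $\Delta_{e,y}$ the change that it causes in $g(y)$. A move changes at most $R$ heights per period, each by at most $KR$. Thus $|\Delta_{e,y}|\leq C/\ell$. The moves that change a given $g(y)$ have total rate at most $C\ell$. Setting
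\[
 \alpha_e=\sum_yp_y\Delta_{e,y},\qquad \beta_e=\sum_yp_y\Delta_{e,y}^2,
\]
we obtain $\sum_ec_e\beta_e\leq C/\ell$.

The change in $M$ is $\Delta_eM=\lambda^{-1}\log\sum_yp_ye^{\lambda\Delta_{e,y}}$. Jensen's inequality and a Taylor expansion give $0\leq\Delta_eM-\alpha_e\leq C\beta_e$, and hence $(\Delta_eM)^2\leq C\beta_e$. It follows that
\[
 \theta^{-1}\big(e^{\theta\sg\sg'\Delta_eM}-1\big)\leq\sg\sg'\alpha_e+C\beta_e .
\]
Now $\sum_ec_e\alpha_e=-\sg\sum_yp_yW^\ell(y)$ and $\partial_sM=-\sg\sum_yp_y\partial_s\Phi$. This proves \eqref{drift}.

For \eqref{slope}, let $d_y=g(y)-g(y-1)$. Then
\[
 d_y=\sg\big(\eta^\ell(y)-\partial_y\Phi\big)+O(1/r),\qquad |d_y|\leq C,\qquad |d_{y+1}-d_y|\leq C/\ell .
\]
For $a<y\leq b$ we have $p_{y-1}=p_ye^{-\lambda d_y}$, so $(p_y-p_{y-1})d_y\geq c\lambda p_yd_y^2$. Summation by parts gives
\[
 c\lambda\sum_{y=a+1}^bp_yd_y^2
 \leq p_bd_b-p_ad_{a+1}-\sum_{y=a+1}^{b-1}p_y(d_{y+1}-d_y)
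 \leq C(p_a+p_b)+\frac C\ell .
\]
Adding the term $y=a$ proves \eqref{slope}.
\end{proof}

\begin{proposition}\label{prop:test}
For every test there are $c>0$ and $r_0$ such that, for any set $Z$ of $n$ points of a grid of mesh $r\geq r_0$,
\[
 \PP(h_{z,r}\text{ fails the test for every }z\in Z)\leq e^{-crn}.
\]
\end{proposition}

\begin{proof}
We choose the parameters in the following order. Apply Proposition~\ref{prop:block} with $\psi=W$ and $\eps=\delta/8$ to get $\kappa$ and $\ell_0$. Set $\lambda=\min\{1,\kappa/(4K)\}$. Choose $\ell\geq\ell_0$ so large that $C(\lambda\ell)^{-1/2}+C/\ell\leq\delta/8$, where $C$ is the constant in \eqref{Gbound} below. Let $\theta$ be given by Proposition~\ref{prop:block} for this $\ell$. Finally let $r$ be large.

Fix $z\in Z$ and suppose that $h_{z,r}$ fails the test. If $(s,y)=z+r(t,x)$, then
\[
 g(s,y)=\sg h(z)+r\sg(h_{z,r}-\phi)(t,x)+O(\ell),\qquad
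 M(s)=\sg h(z)+r\mathfrak m(t)+O(\ell+\lambda^{-1}\log r).
\]
For large $r$, conditions \eqref{F1} and \eqref{F2} therefore give
\[
 p_a,p_b\leq e^{-\lambda\delta r/2}\quad\text{on }[s_1,s_2],\qquad
 Y(s_2)-Y(s_1)\geq-\delta\bar tr/4 .
\]
Let $V_z=\sum_{y\in I}p_yX_y$, where $X_y=|W^\ell(y)-j(\eta^\ell(y))|$. In \eqref{drift} replace $W^\ell(y)$ by $j(\eta^\ell(y))$, and then by $j(\partial_y\Phi)$ using \eqref{slope} and the Cauchy--Schwarz inequality. Since $\sg'(\partial_s\Phi+j(\partial_y\Phi))\geq\delta$, we find
\begin{equation}\label{Gbound}
 \mathcal G\leq-\delta+V_z+C(\lambda\ell)^{-1/2}+C/\ell+C\lambda^{-1/2}e^{-\lambda\delta r/4}
 \leq-\tfrac34\delta+V_z .
\end{equation}
The random variable
\[
 \mathcal E_z=\exp\Big(\theta\big(Y(s_2)-Y(s_1)\big)-\theta\int_{s_1}^{s_2}\mathcal G\,ds\Big)
\]
is the terminal value of a positive martingale that starts at one. We have shown that, when the test is failed,
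\begin{equation}\label{lower}
 \mathcal E_z\exp\Big(\theta\int_{s_1}^{s_2}V_z\,ds\Big)\geq e^{\theta\delta\bar tr/2}.
\end{equation}

The sides of $B$ are at most $\frac12$. Hence two points of $Z$ have either disjoint time intervals, or intervals $I$ at distance at least $r/2$ on the torus. Their martingales have finite variation and no common jumps, so $\EE\prod_z\mathcal E_z\leq1$.

At a given time, collect the weights $p_y$ of all points $z$ whose time interval contains that time, and give weight zero to the other sites. The sum of the weights is the number of these points, and its time integral is $n\bar tr$. Two configurations in one $y$-fiber have height functions that, suitably normalized, differ by at most $K\ell$ everywhere. Their weights $p_y$ thus differ by a factor of at most $e^{2\lambda K\ell}\leq e^{\kappa\ell/2}$, which is \eqref{ratio}. Proposition~\ref{prop:block} gives
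\[
 \EE\exp\Big(\theta\sum_{z\in Z}\int V_z\,ds\Big)\leq e^{n\theta\delta\bar tr/4}.
\]
Multiply the square roots of \eqref{lower} over $z\in Z$ and use the Cauchy--Schwarz inequality. The probability in question is at most
\[
 e^{-n\theta\delta\bar tr/4}\,e^{n\theta\delta\bar tr/8}=e^{-n\theta\delta\bar tr/8}.\qedhere
\]
\end{proof}

\section{Rigidity and line tension}\label{sec:peierls}

We now show that finitely many tests detect every square that is not flat. Let $\bar c=\max_w\sum_{w'}c(w,w')$ and $\Lambda=2KR^2\bar c$. Let $\mathcal K$ be the set of Lipschitz functions $f$ on $\R^2$ with
\[
 f(0,0)=0,\qquad 0\leq\partial_xf\leq K,\qquad|\partial_tf|\leq\Lambda .
\]
It is compact for locally uniform convergence.

\begin{lemma}\label{lem:rigid}
If $f\in\mathcal K$ fails no test, then $f(t,x)=kx-j(k)t$ for some $k\in[0,K]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:liouville}, it suffices to show that $\partial_t\phi+j(\partial_x\phi)=0$ at every local extremum of $f-\phi$, for $\phi\in C^2$. Suppose instead that $\sg(f-\phi)$ has a local maximum at $z_*=(t_*,x_*)$, and that $\partial_t\phi+j(\partial_x\phi)$ is nonzero there, with sign $\sg'$. Adding $\sg|z-z_*|^2$ to $\phi$ makes the maximum strict.

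Choose a small interval $[x_1,x_2]$ around $x_*$, and then small $\bar t$ and $\delta$. On the time interval $[t_*-\bar t,t_*+\bar t]$ we then have $|\partial_t\phi+j(\partial_x\phi)|\geq\delta$, condition \eqref{F1}, and $\mathfrak m(t)\leq\mathfrak m(t_*)$. Take $[t_1,t_2]=[t_*-\bar t,t_*]$ if $\sg\sg'=1$, and $[t_1,t_2]=[t_*,t_*+\bar t]$ otherwise. The left side of \eqref{F2} is then nonnegative, so $f$ fails a test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peierls}]
Let $\mathcal K_\eps$ be the compact set of $f\in\mathcal K$ whose uniform distance on $[0,1]^2$ from each function $kx-j(k)t$, $k\in[0,K]$, is at least $\eps/2$. By Lemma~\ref{lem:rigid}, each such $f$ fails some test. Since \eqref{F1} and \eqref{F2} are strict, all functions uniformly close to $f$ on $B$ fail the same test. Compactness gives finitely many tests and numbers $L\in\N$ and $\alpha\in(0,\eps/2]$ with the following property. Any function that is within $\alpha$, on $[-L,L]^2$, of an element of $\mathcal K_\eps$ fails one of these tests.

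We next control the regularity in time. Construct the process from independent Poisson clocks of rate $\bar c$, one at each site, so that a move at $x$ can occur only when the clock at $x$ rings. The height at a given site is affected by $R$ clocks. Tile $[-L,L]^2$ by squares of a small side $\gamma\leq\frac12$. To each tile, with corner $(t,x)$, and each $z=(s_0,y_0)$, associate the following event: the $R$ clocks that affect the site $\lceil y_0+rx\rceil$ ring more than $2R\bar c\gamma r$ times during $s_0+r[t,t+\gamma]$. This event has probability at most $e^{-cr}$. For a fixed tile and large $r$, these events are independent as $z$ ranges over the grid.

If none of these events occurs at $z$, then $f=h_{z,r}$ satisfies, on $[-L,L]^2$,
\[
 |f(t,x)-f(t',x)|\leq\Lambda(|t-t'|+2\gamma)+2K(\gamma+1/r)\leq\Lambda|t-t'|+\alpha,
\]
provided that $\gamma$ is small and $r$ is large. The function
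\[
 \tilde f(t,x)=\inf_{|t'|\leq L}\{f(t',x)+\Lambda|t-t'|\}
\]
then satisfies $0\leq f-\tilde f\leq\alpha$ on $[-L,L]^2$. Hence $\tilde f-\tilde f(0,0)$ belongs to $\mathcal K$ and is within $\alpha$ of $f$ there. If $z+[0,r]^2$ is not $\eps$-flat, this element lies in $\mathcal K_\eps$, and $f$ fails one of the chosen tests.

Thus there are $q=q(\eps)$ types of events, one for each test and one for each tile, such that every non-flat square produces an event of some type. By Proposition~\ref{prop:test} and independence, a given type occurs at $n'$ prescribed grid points with probability at most $e^{-c_1rn'}$. Among $n$ non-flat squares, at least $n/q$ share a type. The probability in the theorem is therefore at most $q2^ne^{-c_1rn/q}$, which is at most $e^{-crn}$ for large $r$.
\end{proof}

\section{Comparison of microscopic and macroscopic averages}\label{sec:scales}

For a square $Q=[s,s+r]\times[y,y+r]$, define the mean density and the mean current by
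\[
 u_Q=\frac1{r^2}\int_s^{s+r}\big[h(t,y+r)-h(t,y)\big]dt,\qquad
 J_Q=-\frac1{r^2}\int_y^{y+r}\big[h(s+r,x)-h(s,x)\big]dx .
\]
Each is the average of its values on the four dyadic children of $Q$. Given $\eps$ and $\ell$, let $\beta_\ell(Q)$ be the fraction of $Q$ covered by dyadic subsquares of side at least $\ell$ that are not $\eps$-flat. The square $Q$ itself counts as a subsquare. The first estimate is deterministic.

\begin{lemma}\label{lem:square}
For every $\delta>0$ there is $\eps\in(0,1)$ such that, for every square $Q$ of side $r$ and every integer $1\leq\ell\leq\sqrt\eps\,r$,
\[
 \frac1{|Q|}\int_Q|\eta^\ell-u_Q|\leq\delta+K\beta_\ell(Q).
\]
\end{lemma}

\begin{proof}
We may assume that $Q$ is $\eps$-flat, since otherwise $\beta_\ell(Q)=1$. Choose $n$ so that $r'=2^{-n}r$ satisfies $\ell\leq\sqrt\eps\,r'<2\ell$. Pick a point uniformly in $Q$, and let $Q=Q_0\supset\dots\supset Q_n$ be the dyadic squares that contain it. Then $(u_{Q_i},J_{Q_i})$ is a martingale. Let $\sigma$ be the first index for which $Q_i$ is not $\eps$-flat, or $\sigma=n$ if there is none.

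If a square is $\eps$-flat with slope $k$, and $Q'$ is this square or one of its children, then
\[
 |u_{Q'}-k|\leq4\eps,\qquad |J_{Q'}-j(k)|\leq4\eps .
\]
The martingale stopped at $\sigma$ therefore has increments at most $8\eps$ in its first component, and it satisfies $|J_{Q_i}-j(u_{Q_i})|\leq C\eps$ for $i\leq\sigma$. By Lemma~\ref{lem:mart}, the mean of $|u_{Q_\sigma}-u_Q|$ is at most $\delta/2$ if $\eps$ is small.

Outside a fraction $\beta_\ell(Q)$ of the points, all the $Q_i$ are $\eps$-flat and $\sigma=n$. Outside a further fraction $(\ell+1)/r'\leq2\sqrt\eps$, the block that defines $\eta^\ell$ lies in $Q_n$. At the remaining points,
\[
 |\eta^\ell-u_{Q_n}|\leq2\eps r'/\ell+4\eps\leq8\sqrt\eps .
\]
The average in the lemma is thus at most $\delta/2+(8+2K)\sqrt\eps+K\beta_\ell(Q)$.
\end{proof}

\begin{proposition}\label{prop:two}
For every $\delta>0$ there is $C_\delta\geq1$ with the following property. Let $m,T\in\N$, $A\geq1$ and $s\geq0$, and tile $[s,s+TN]\times(\R/N\Z)$ by the $Tm^2$ squares $Q$ of a grid of mesh $N/m$. For every $\mu$, with $\PP_\mu$-probability at least $1-e^{-AN}$,
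\begin{equation}\label{two}
 \sum_Q\Big(\frac1{|Q|}\int_Q|\eta^\ell-u_Q|-\delta\Big)_+\leq C_\delta\Big(Am+\frac{Tm^2}\ell\Big)
\end{equation}
holds simultaneously for all integers $\ell$ with $C_\delta\leq\ell\leq N/(C_\delta m)$.
\end{proposition}

\begin{proof}
Take $\eps$ from Lemma~\ref{lem:square}, and then $c$ and $r_0$ from Theorem~\ref{thm:peierls}. Let $r_i=2^{-i}N/m$. There are $M_i=4^iTm^2$ dyadic subsquares of side $r_i$. Let $n_i$ be the number of those that are not $\eps$-flat.

For $r_i\geq r_0$, expand the exponential over subsets of squares and apply Theorem~\ref{thm:peierls}:
\[
 \EE\,e^{cr_in_i/2}\leq\big(1+e^{-cr_i/2}\big)^{M_i}\leq e^{M_i}.
\]
By \eqref{change} and Markov's inequality,
\[
 n_i\leq\frac2{cr_i}\big[(C_0+A+1)N+M_i\big]
\]
outside an event of $\PP_\mu$-probability $e^{-(A+1)N}$. There are at most $e^N$ relevant indices $i$, so these bounds all hold with probability at least $1-e^{-AN}$. On that event, for every $\ell\geq r_0$,
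\[
 \sum_Q\beta_\ell(Q)\leq\sum_{i:\,r_i\geq\ell}4^{-i}n_i
 \leq\frac4c\Big[(C_0+A+1)m+\frac{Tm^2}\ell\Big].
\]
Lemma~\ref{lem:square} now gives \eqref{two}.
\end{proof}

\section{Local equilibrium and the Euler equation}\label{sec:euler}

It remains to combine Proposition~\ref{prop:two} with the ordinary one-block estimate. We write $\langle\cdot\rangle$ for the average over $[0,TN]\times[0,N]$.

\begin{proof}[Proof of Theorem~\ref{thm:repl}]
Let $\gamma\in(0,1)$. Choose $m$ and $\ell_1\geq C_\gamma$ such that $C_\gamma(A+1)/m\leq\gamma$ and $C_\gamma/\ell_1\leq\gamma$. Let $\bar u$ be the function equal to $u_Q$ on each square $Q$ of the grid of mesh $N/m$. Dividing \eqref{two} by $Tm^2$ shows that, outside an event of probability $e^{-(A+1)N}$,
\begin{equation}\label{ubar}
 \langle|\eta^{\ell'}-\bar u|\rangle\leq3\gamma\qquad\text{for all }\ell_1\leq\ell'\leq N/(C_\gamma m).
\end{equation}
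Increase $\ell_1$ if necessary, and apply Proposition~\ref{prop:block} with $\eps=\gamma$, $\ell=\ell_1$ and $p_x\equiv1$. Together with \eqref{change} it gives
\[
 \PP_\mu\big(\langle|\psi^{\ell_1}-\widehat\psi(\eta^{\ell_1})|\rangle>3\gamma\big)\leq e^{C_0N-\theta\gamma TN^2}.
\]
For large $N$, the two exceptional events have total probability at most $e^{-AN}$. Outside them, $\langle|\psi^{\ell_1}-\widehat\psi(\bar u)|\rangle\leq C\gamma$, where $C$ depends only on $\psi$ and the model.

Now let $\ell_1/\gamma\leq\ell\leq\gamma N/m$. Then $\psi^\ell(t,x)$ differs by at most $C\gamma$ from the average of $\psi^{\ell_1}(t,x+i)$ over $0\leq i<\ell$. Moreover $\bar u(t,x+i)=\bar u(t,x)$ for all these $i$, except on a fraction $\gamma$ of the points. Hence $\langle|\psi^\ell-\widehat\psi(\bar u)|\rangle\leq C\gamma$. Combining this with \eqref{ubar} and taking $\gamma$ small proves the theorem.
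\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euler}]
Part (ii) follows from \eqref{two} with $\ell=\ell_N$, after doubling the constant, because $Tm^2/\ell_N\to0$.

We turn to (i). The rescaled functions $\bar u$ in \eqref{ubar} lie in a bounded subset of a finite-dimensional space. Thus, for each $A$ and each $k\in\N$, there is a compact set $\mathcal C_k\subset L^1$ such that
\[
 \PP_{\mu_N}\big(\operatorname{dist}(u_N,\mathcal C_k)>2^{-k}\big)\leq e^{-(A+k)N}
\]
for all large $N$. Each single law on $L^1$ is tight, so after enlarging $\mathcal C_k$ this holds for all $N$. The set of functions within $2^{-k}$ of $\mathcal C_k$ for every $k$ is compact, and its complement has probability at most $e^{-AN}$. This is exponential tightness.

For $G\in C_c^\infty([0,T)\times\T)$ let
\[
 \mathcal R_G(u)=\iint\big(u\,\partial_tG+j(u)\,\partial_xG\big)\,dx\,dt,
\]
which is continuous on $L^1$. Apply Dynkin's formula to $N^{-1}\sum_xG(t,x/N)\eta_{Nt}(x)$ and sum by parts. This gives
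\begin{equation}\label{dynkin}
\begin{split}
 \mathcal R_G(u_N)+\frac1N\sum_xG(0,x/N)\eta_0(x)
 ={}&\iint\big[j(u_N)-W^{\ell_N}(Nt,Nx)\big]\partial_xG\,dx\,dt\\
 &-\mathfrak M_N+O(\ell_N/N),
\end{split}
\end{equation}
where $\mathfrak M_N$ is the terminal value of a martingale. By conservation of mass its jumps are $O(N^{-2})$, and they occur at total rate $O(N^2)$ in macroscopic time. Hence $\EE_{\mu_N}e^{\pm\xi\mathfrak M_N}\leq e^{C\xi^2/N^2}$ for $0\leq\xi\leq N^2$. Together with Theorem~\ref{thm:repl}, this shows that the right side of \eqref{dynkin} exceeds any fixed positive number in absolute value only with superexponentially small probability.

If $u$ is not a weak solution, then for some $G$ with $G(0,\cdot)=0$ the quantity $|\mathcal R_G|$ is bounded below on a neighborhood of $u$. This neighborhood has superexponentially small probability. The intersection of $\mathcal F$ with a compact set is covered by finitely many such neighborhoods, and (i) follows.

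For (iii), tightness in $L^1_{\rm loc}$ follows from (i). Passing to the limit in \eqref{dynkin} for a countable dense family of functions $G$ shows that $u$ is almost surely a weak solution with initial value $u_0$. The sum in (ii) is continuous on $L^1_{\rm loc}$. Taking $A=1$ and letting $T\to\infty$, we obtain, for each grid of mesh $1/m$ starting at a time $t_0\geq0$,
\begin{equation}\label{count}
 \sum_Q(\osc_Qu-\delta)_+\leq C_\delta m\qquad\text{almost surely},
\end{equation}
where the sum runs over all its squares in $[t_0,\infty)\times\T$. The case $m=1$, with $\delta$ arbitrary, shows that the oscillation on $[T,T+1]\times\T$ tends to zero. Conservation of mass identifies the limiting constant.

Finally, consider the four grids of mesh $1/m$ with origins in $\{0,\frac1{2m}\}^2$. Every square of side $1/(2m)$ in $\{t\geq0\}$ lies in a square of one of them. Let $\Sigma^{m_0}$ be the set of centers of such squares that have oscillation greater than $\delta$ for every $m\geq m_0$. For each $m\geq m_0$, this set is covered by grid squares with oscillation greater than $\delta/4$. By \eqref{count} with $\delta/8$ in place of $\delta$, there are at most $32C_{\delta/8}\,m/\delta$ of these. Thus $\mathcal H^1(\Sigma^{m_0})$ is bounded independently of $m_0$. The increasing union of the sets $\Sigma^{m_0}$ contains $\Sigma_\delta(u)$. It suffices to treat rational $\delta$, and the proof is complete.
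\end{proof}

\appendix
\section{Equivalence of ensembles and analytic tools}

The first lemma is a standard large deviation form of the equivalence of ensembles. We include the proof because we need uniformity in the density.

\begin{lemma}\label{lem:ensembles}
For every local $\psi$ and $\eps>0$ there are $\kappa>0$ and $\ell_0$ such that
\[
 \pi_N(X_x>\eps\mid\FF)\leq e^{-\kappa\ell}
\]
for all $\ell\geq\ell_0$, all $N\geq2\ell$ and every $x$-fiber $\FF$.
\end{lemma}

\begin{proof}
For $w\in S^\ell$, let $\mathsf e_w$ be the shift-invariant empirical measure of its periodic extension. On a fiber, the word $w$ in the block has weight proportional to $\exp(-\ell\,\mathsf e_w(\mathcal U)+O(1))$, and $\psi^\ell(x)=\mathsf e_w(\psi)+O(1/\ell)$. We use the large deviation upper bound for empirical measures \cite[Chapter 15]{Ge}. It states that, for a closed set $\mathcal C$ of shift-invariant measures,
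\[
 \limsup_{\ell\to\infty}\frac1\ell\log\sum_{w:\,\mathsf e_w\in\mathcal C}e^{-\ell\,\mathsf e_w(\mathcal U)}\leq\max_{\mathcal C}\mathcal P .
\]

If the lemma is false, there is a sequence of fibers with $\ell\to\infty$, with block densities converging to some $\rho$, and with $\pi_N(X_x>\eps\mid\FF)=e^{-o(\ell)}$. For each $\gamma>0$, the words with $X_x>\eps$ eventually have $\mathsf e_w$ in
\[
 \mathcal C_\gamma=\big\{\nu:\ |\nu(\eta(0))-\rho|\leq\gamma,\ |\nu(\psi)-\widehat\psi(\rho)|\geq\eps/2\big\}.
\]
By compactness, upper semicontinuity and uniqueness of the maximizer, $\max_{\mathcal C_\gamma}\mathcal P<\mathcal P(\nu_\rho)$ for small $\gamma$.

On the other hand, the Shannon--McMillan and ergodic theorems for $\nu_\rho$ give a set of words of density $\rho+o(1)$ whose total weight is $e^{\ell\mathcal P(\nu_\rho)-o(\ell)}$. By changing $o(\ell)$ letters we can give each of them exactly the sum prescribed by $\FF$. This map is at most $e^{o(\ell)}$-to-one and changes weights by a factor $e^{o(\ell)}$. The whole fiber therefore has weight at least $e^{\ell\mathcal P(\nu_\rho)-o(\ell)}$. The conditional probability is then exponentially small, which is a contradiction.
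\end{proof}

The next lemma uses the classical correspondence between the two notions of solution in one dimension \cite{CL,Kr,KR}. It states that if $f$ is a Lipschitz viscosity solution of $\partial_tf+j(\partial_xf)=0$ on $[t_0,\infty)\times\R$, then $\partial_xf$ is the Kruzhkov entropy solution of \eqref{euler} with datum $\partial_xf(t_0,\cdot)$. The case of general Lipschitz data follows from that of data with smooth compactly supported derivative, by finite speed of propagation and continuous dependence for both problems.

\begin{lemma}\label{lem:liouville}
Let $f\in\mathcal K$. Suppose that $\partial_t\phi+j(\partial_x\phi)=0$ at every local extremum of $f-\phi$, for every $\phi\in C^2(\R^2)$. Then $f(t,x)=kx-j(k)t$ for some $k\in[0,K]$.
\end{lemma}

\begin{proof}
The function $f$ is a viscosity solution with flux $j$, and $f(-t,x)$ is a viscosity solution with flux $-j$. Hence $u=\partial_xf$ satisfies Kruzhkov's inequalities in both directions:
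\[
 \partial_t|u-k|+\partial_x\big[\operatorname{sgn}(u-k)(j(u)-j(k))\big]=0\quad\text{in }\mathcal D'(\R^2),\qquad k\in\R .
\]
Differentiate in $k$ at a value for which $\{u=k\}$ is a null set; this excludes only countably many values. We find that $\chi_k=\mathbf 1_{u>k}$ solves $\partial_t\chi_k+j'(k)\partial_x\chi_k=0$. Thus $\chi_k(t,x)=b_k(x-j'(k)t)$ for some indicator function $b_k$.

Suppose that $u$ is not constant. Since $j$ is analytic and not affine, there are admissible values $k<k'$, strictly between the essential infimum and supremum of $u$, with $j'(k)\neq j'(k')$. A linear change of variables gives
\[
 |j'(k)-j'(k')|\iint_{\R^2}\chi_{k'}(1-\chi_k)\,dx\,dt=\int_\R b_{k'}\int_\R(1-b_k)>0 .
\]
But $\chi_{k'}(1-\chi_k)=0$. Hence $u$ equals a constant $k$. A Lipschitz viscosity solution satisfies its equation almost everywhere, so $\partial_tf=-j(k)$.
\end{proof}

The last lemma says that a martingale with small steps cannot travel along a curved graph. Its constants do not depend on the number of steps.

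\begin{lemma}\label{lem:mart}
For every $\delta>0$ there is $\eps>0$ with the following property. If $(U_i,J_i)_{0\leq i\leq n}$ is a martingale with $U_i\in[0,K]$, $|U_{i+1}-U_i|\leq\eps$ and $|J_i-j(U_i)|\leq\eps$, then $\mathbf E|U_n-U_0|\leq\delta$.
\end{lemma}

\begin{proof}
Since $j''$ has finitely many zeros, there are $c,\gamma>0$ and intervals $I_1,\dots,I_q\subset[0,K]$ of length $4\gamma$ such that $|j''|\geq c$ on each of them, and every subinterval of $[0,K]$ of length $\delta/2$ contains one of them. Assume $\eps\leq\gamma/2$.

Fix one of these intervals $I$, with midpoint $k$. Let $\sigma_1$ be the first time at which $|U_i-k|\leq\gamma/2$. Let $\sigma_2$ be the first later time at which $|U_i-k|\geq3\gamma/2$. Set either time equal to $n$ if it does not occur. If $\sigma_1<\sigma_2$, then $U_{\sigma_1}$ and $U_{\sigma_2}$ both lie in $I$. If $I$ lies between $U_0$ and $U_n$, then $|U_{\sigma_2}-U_{\sigma_1}|\geq\gamma$.

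Optional stopping for $U$ and $J$ gives
\[
 \Big|\mathbf E\big[j(U_{\sigma_2})-j(U_{\sigma_1})-j'(U_{\sigma_1})(U_{\sigma_2}-U_{\sigma_1})\big]\Big|\leq2\eps .
\]
The expression inside the expectation has a fixed sign, and its absolute value is at least $\frac c2(U_{\sigma_2}-U_{\sigma_1})^2$. Hence $I$ lies between $U_0$ and $U_n$ with probability at most $4\eps/(c\gamma^2)$. Summing over the intervals, we obtain
\[
 \mathbf E|U_n-U_0|\leq\frac\delta2+\frac{4Kq\,\eps}{c\gamma^2},
\]
which is at most $\delta$ for small $\eps$.
\end{proof}

\end{document}
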